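\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\ch}{ch}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\title[Quot schemes and bases of theta sections]{Quot schemes and bases of theta sections on del Pezzo surfaces}
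\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the ideal sheaf quotients with semistable kernel of a general stable bundle on a del Pezzo surface, in expected dimension zero. Their number equals the dimension of the space of sections of the theta bundle on the Hilbert scheme of $n$ points. This holds for all $n$ and with no ampleness assumption. The quotients give dual bases on the two sides of Le Potier's strange duality, which is therefore an isomorphism. We obtain the same count for quotients of any positive rank, always on $\PP^2$ and outside a special configuration of small discriminant on the other del Pezzo surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Fix a complex del Pezzo surface $S$ with canonical class $K$ and degree $d=K^2$. Slopes $\mu$ and stability refer to $-K$. For a Chern character $x$ of rank $r(x)$, let $M(x)$ be the moduli space of Gieseker-semistable sheaves. We call two classes $e,f$ with $\chi(e,f)=0$ a \emph{good pair} if
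\begin{enumerate}[(a)]
\item $r(e)\ge2$, $r(f)\ge1$, and $\mu(e)<\mu(f)$;
\item $M(e^\vee)$ and $M(f)$ contain stable sheaves and have expected dimension at least $2$, that is, $\chi(e,e)<0$ and $\chi(f,f)<0$;
\item $\RHom(E,F)=0$ for some vector bundle $E^*\in M(e^\vee)$ and some $F\in M(f)$.
\end{enumerate}
Candidates for strange duality in the sense of \cite{BGJ} are good as soon as they satisfy (a) and (b). The determinant of $\RHom(E,F)$ is a nonzero section $\theta(E,F)$ of a line bundle $\Theta_f\boxtimes\Theta_{e^\vee}$, and Le Potier's conjecture predicts that the resulting map
\[
\SD_{e,f}\colon H^0(M(f),\Theta_{e^\vee})^*\to H^0(M(e^\vee),\Theta_f)
\]
is bijective. (If a line bundle does not descend to the coarse moduli space, its sections are taken on the moduli stack.)

Let $V$ be a general stable bundle of class $v=e+f$. Write $\Quot^\circ(V,f)$ for the open subscheme of the quot scheme that parametrizes sequences
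\[
0\to E\to V\to F\to 0
\]
with $E$ and $F$ slope-semistable of classes $e$ and $f$. An argument of Marian and Oprea \cite{MO} shows that the reduced isolated points $(E_i,F_i)$ with stable terms give independent sections $\theta(E_i,\cdot)$. The problem is to decide whether these sections span.

Bertram, Goller, and Johnson \cite{BGJ} studied this for $f=(1,0,-n)$ and $L=-c_1(e)$ sufficiently ample. They matched an expected length of the quot scheme with $h^0(S^{[n]},\Theta_{e^\vee})$ for $n\le7$, and they proved finiteness and reducedness on $\PP^2$. The strongest later result on this count that we know is due to Goller and Lin \cite{GL}. Using the Segre--Verlinde correspondence of G\"ottsche and Mellit \cite{GM}, they prove the equality and the injectivity of $\SD_{e,f}$ for all $n$, on $\PP^2$ and on certain blowups of Hirzebruch surfaces, still for sufficiently positive $L$. Both papers compare an intersection number with an Euler characteristic, and both use positivity to interpret these numbers. We remove the positivity assumption, and we also compute the space of sections on the other side.

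\begin{thmA}
Let $n\ge1$, let $f=(1,0,-n)$, and let $(e,f)$ be any good pair on any del Pezzo surface. For general $V$, the scheme $\Quot^\circ(V,f)$ is finite and reduced, and
\[
\#\Quot^\circ(V,f)=h^0(S^{[n]},\Theta_{e^\vee})=h^0(M(e^\vee),\Theta_f).
\]
The sections $\theta(E_i,\cdot)$ and $\theta(\cdot,F_i)$ are bases of the two spaces, and $\SD_{e,f}$ is an isomorphism.
\end{thmA}

The concluding section of \cite{BGJ} also asks about quotients other than ideal sheaves. In higher rank the natural spaces of sections live on the stacks $\cM^\mu(x)$ of slope-semistable torsion-free sheaves:
\[
W_f=H^0(\cM^\mu(f),\Theta_{e^\vee}),\qquad W_{e^\vee}=H^0(\cM^\mu(e^\vee),\Theta_f).
\]
We say that a slope-semistable exceptional bundle $X$ \emph{blocks} $(e,f)$ if
\[
\mu(X)\ge\mu(v),\qquad \RHom(V,X)=0\text{ for general }V,\qquad \chi(X,f)+\chi(f,X)>0.
\]
When $r(f)\ge2$, the \emph{dual pair} $(f^\vee,e^\vee)$ is good as well. We use the discriminant $\Delta=(c_1^2-2r\ch_2)/2r^2$.

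\begin{thmB}
Let $(e,f)$ be a good pair and let $V$ be general. Then $\Quot^\circ(V,f)$ is finite and reduced. If $(e,f)$ or its dual pair has no blocking bundle, then the $\theta(E_i,\cdot)$ form a basis of $W_f$ and the $\theta(\cdot,F_i)$ form a basis of $W_{e^\vee}$. This hypothesis holds in each of the following cases:
\begin{enumerate}[(a)]
\item $r(f)=1$;
\item $S=\PP^2$;
\item $d\ge2$ and $\max\{\Delta(e),\Delta(f)\}\ge1$;
\item $d=1$ and $\min\{\Delta(e),\Delta(f)\}\ge1$.
\end{enumerate}
\end{thmB}

Lemma \ref{l:gieseker} compares the two notions of semistability. Together with Theorem B it gives Theorem A and the following statement.

\begin{cor}\label{c:sd}
Let $(e,f)$ be a good pair. If $S=\PP^2$, or if $\Delta(e)>1$ and $\Delta(f)>1$, then $\SD_{e,f}$ is an isomorphism of spaces of dimension $\#\Quot^\circ(V,f)$.
\end{cor}

Our proof computes neither of the two numbers. It establishes the interpolation formula
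\begin{equation}\label{e:interp}
s=\sum_i\frac{s(F_i)}{\theta(E_i,F_i)}\,\theta(E_i,\cdot)\qquad(s\in W_f)
\end{equation}
by showing that the right side, as a function of $V$, has no poles. For this we must control the limits of the sequences $E_i\to V\to F_i$ along divisors in $M(v)$. After preliminaries in \S\ref{s:general} and the proof of finiteness in \S\ref{s:finite}, we construct in \S\ref{s:heart} an abelian category of complexes in which to take these limits. The main step is \S\ref{s:limits}, where the Hodge index theorem forces the limits to be unobstructed. Blocking bundles are studied in \S\ref{s:blocking}, and \S\ref{s:interp} completes the proof. Related work and the remaining cases are discussed in \S\ref{s:concluding}.

\section{General sheaves and determinant bundles}\label{s:general}

\subsection{The Euler form}
Put $\deg x=-K.c_1(x)$ and
\begin{align*}
\langle x,y\rangle&=\chi(x,y)-\chi(y,x)=r(x)\deg y-r(y)\deg x,\\
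(x,y)&=-\tfrac12\big(\chi(x,y)+\chi(y,x)\big),\qquad q(x)=(x,x)=c_1^2-2r\ch_2-r^2.
\end{align*}
For classes of nonzero rank, put $\bar q=q/r^2=2\Delta-1$. With $\xi=c_1(y)/r(y)-c_1(x)/r(x)$, Riemann--Roch reads
\begin{equation}\label{e:rr}
\chi(x,y)=\tfrac12r(x)r(y)\big(\xi.(\xi-K)-\bar q(x)-\bar q(y)\big).
\end{equation}
By the Hodge index theorem, $q$ is nondegenerate with exactly two positive directions, and $q\le0$ on classes of rank and degree zero. If $r(x)>0$, then $q$ is Lorentzian on the hyperplane $\langle x,\cdot\rangle=0$. So if also $q(x)>0$ and $x=x_1+x_2$ in this hyperplane, then
\begin{equation}\label{e:hodge}
(x_1,x_2)\ge(x,x_1)(x,x_2)/q(x),
\end{equation}
with equality only if $x_1$ is proportional to $x$.

We need two parity rules for integral classes. First, $2(x,y)\equiv\langle x,y\rangle \pmod 2$. Second, $q\equiv r+(r+1)\deg \pmod 2$, so $q(x)$ is even exactly when $r(x)$ and $\deg x$ are both even.

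\subsection{Kodaira--Spencer classes}
Fix a smooth curve $C\in|-K|$. Restrictions to $C$ are derived. Every complex on the elliptic curve $C$ is a sum of shifted semistable sheaves. A semistable sheaf has a \emph{phase} in $(0,1]$ that increases with its slope, and the shift $[1]$ adds $1$ to the phase. Between semistable objects of phases $\phi$ and $\phi'$ there are no maps if $\phi>\phi'$, and there are nonzero maps if $\phi<\phi'<\phi+1$.

Let $R$ be a $\CC$-algebra. A derivation $\partial$ of $R$ over $\CC$ defines a self-extension of the bimodule $R$. Hence it defines a class $\ks_\partial(X)\in\Ext^1(X,X)$ for every perfect complex $X$ on $S_R$. This is the Kodaira--Spencer class of the family $X$. It commutes with all morphisms and with restriction to $C$.

Over an algebraically closed field $k\supset\CC$, let $c(X)$ be the codimension of the space of these classes in $\Ext^1(X,X)$. The geometric generic point of a codimension $c$ subvariety of a smooth versal family has $c(X)\le c$. An object is \emph{simple} if $\End(X)=k$. Part (a) below is a standard estimate, as in \cite{DLP}.

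\begin{lem}\label{l:ks}
\begin{enumerate}[(a)]
\item For a triangle $N\to X\to Q$, the map $\Ext^1(X,X)\to\Ext^1(N,Q)$ kills all Kodaira--Spencer classes. If $\Ext^2(X,N)=\Ext^2(Q,Q)=0$, or if $\Ext^2(Q,X)=\Ext^2(N,N)=0$, then it is surjective and $\ext^1(N,Q)\le c(X)$.
\item Suppose $X$ is simple, $\Ext^{<0}(X,X)=0$, and $\Ext^{\le0}(X,X(K))=0$. If $X|_C=\bigoplus X_i$, then $\sum_{i<j}|\chi(X_i,X_j)|\le c(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from naturality and the long exact sequences. In (b), the groups $\Ext^i_C(X|_C,X|_C)$ vanish for $i<0$, hence for $i>1$ by duality. So the off-diagonal part of $\Ext^1_C$ has dimension at least the stated sum. The image of $\Ext^1(X,X)$ in $\Ext^1_C$ is the kernel of the trace map to $\Ext^2(X,X(K))=k$, so it contains the off-diagonal part. Kodaira--Spencer classes are diagonal.
\end{proof}

\subsection{General sheaves}
The stacks $\cM^\mu(x)$ are smooth, because $\Ext^2$ vanishes between slope-semistable sheaves of the same slope. For $d\ge3$, the irreducibility in the next lemma is due to Walter \cite{Wal}. Our argument for it is Mukai's, in the form used in \cite{KLS}.

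\begin{lem}\label{l:general}
\begin{enumerate}[(a)]
\item A general deformation of a simple torsion-free sheaf is slope-stable and restricts to a semistable bundle on $C$.
\item If $r(x)>0$, $q(x)>0$, and $M(x)$ contains a stable sheaf, then $\cM^\mu(x)$ is irreducible and its general member is slope-stable.
\item The sheaves that are not locally free have codimension at least $r(x)-1$ in $\cM^\mu(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For a simple torsion-free sheaf $F$, multiplication by the equation of $C$ shows $\Hom(F,F(K))=0$. So deformations are unobstructed, and we may assume $c(F)=0$. By Lemma \ref{l:ks}(b), $F|_C$ is semistable, so $F$ is slope-semistable. Suppose $F_1\subset F$ is a proper saturated subsheaf of the same slope, with quotient $F_2$. Lemma \ref{l:ks}(a) gives $\chi(F_2,F_1)=\chi(F_1,F_2)\ge0$. Since $F$ is simple, $\Hom(F_2,F_1)=0$. Hence $\Ext^1(F_2,F_1)=0$ and $F$ splits, which is absurd.

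(b) Let $G$ be stable of class $x$. If $Y$ is slope-stable of the same slope and smaller rank, then $\Hom(Y,G)$ or $\Hom(G,Y)$ vanishes, so $(x,Y)\ge0$. By \eqref{e:hodge}, any $F_1,F_2$ as above have $(F_1,F_2)>0$. So Lemma \ref{l:ks}(a) shows that the generic member of every component is slope-stable.

Fix a component of $M(x)$. It has dimension $n=q(x)+1$. It is dominated by a smooth projective $n$-fold carrying a family $\mathcal G$ of semistable sheaves: resolve a suitable subvariety of the fine projective moduli space of pairs $\OO(jK)\to F$, with $j\gg0$, that are stable for a small parameter \cite{Lin}. For stable $G$, the locus $\{y:\mathcal G_y\cong G\}$ is the degeneracy locus of the two-term complex $\RHom(G,\mathcal G)$, and its expected codimension is $n$. Its Porteous number depends only on $x$. This number is positive for general $G$ in the chosen component, and it would be zero for $G$ in any other component.

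(c) We have $H^2(\mathcal Hom(F,F))=H^2(\mathcal Hom(F^{**},F^{**}))=0$, so deformations of $F$ map smoothly to deformations of its stalks. A local presentation matrix of size $a\times(a+r)$ drops rank in codimension $r+1$, and the singular point has two parameters.
\end{proof}

\subsection{Determinant bundles}
A full exceptional collection resolves the diagonal of $S$. It therefore filters $\RHom(E,F)$ by tensor products of a complex depending on $E$ with one depending on $F$. This gives a functorial isomorphism
\[
\det\RHom(E,F)^{-1}\cong\Theta_f(E)\otimes\Theta_{e^\vee}(F)
\]
for arbitrary families of perfect complexes of classes $e$ and $f$. The section $\theta$ is regular wherever $\RHom(E,F)$ is concentrated in degrees $0$ and $1$. In particular, a section in $W_f$ has an order of vanishing, possibly negative, along any one-parameter family of complexes whose generic member lies in $\cM^\mu(f)$.

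\begin{lem}\label{l:gieseker}
The restriction $W_f\to H^0(M(f),\Theta_{e^\vee})$ is bijective if $r(f)=1$, if $c_1(e)\in\mathbb QK$, or if $\Delta(f)>1$. The same holds with $f$ and $e^\vee$ exchanged.
\end{lem}

\begin{proof}
The first case is clear. In the others, we must extend sections across a divisor of $\cM^\mu(f)$ whose generic member $F$ is Gieseker-unstable. Let $F_1$ be its maximal destabilizing subsheaf and let $F_2=F/F_1$.

If $c_1(e)\in\mathbb QK$, then $\chi(e,F_1)>0$ by \eqref{e:rr}. Modifying a transversal one-parameter family along $F\to F_2$ lowers the order of every section by $\chi(e,F_1)$. By Langton's theorem \cite[Theorem 2.B.1]{HL}, finitely many such steps make the special fiber semistable, and then the order is nonnegative. So it was nonnegative to begin with.

If $\Delta(f)>1$, there is no such divisor. Indeed, Lemma \ref{l:ks}(a) would give $(F_1,F_2)\le1$. The integers
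\[
(f,F_i)\ge r(f)r(F_i)\big(\Delta(f)+\Delta(F_i)-1\big)
\]
are positive by Bogomolov's inequality, and $F_1$ is not proportional to $f$. So \eqref{e:hodge} forces $(F_1,F_2)=1$ and $(f,F_i)=1$ for some $i$. Then $q(F_i)=0$, so $\Delta(F_i)=\frac12$, and the displayed inequality gives $(f,F_i)>1$.
\end{proof}

\section{Finite quot schemes}\label{s:finite}

From now on $(e,f)$ is a good pair. We use the positive integers
\[
A=q(e),\qquad B=q(f),\qquad D=\langle e,f\rangle,\qquad \kappa=q(v)=A+B+D.
\]
Let $\cZ$ be the stack of sequences $0\to E\to V\to F\to0$ with $E$ locally free, $E$ and $F$ slope-semistable, and $\RHom(E,F)=0$. For such $E$ and $F$ we have $\Hom(F,E)=0$ and $\Ext^2(F,E)=\Hom(E,F(K))^*=0$. So $\Ext^1(F,E)$ has constant dimension $D$, and $\cZ$ is irreducible.

The map from $\cZ$ to the stack of sheaves $V$ is \'etale, since $\RHom(E,F)=0$. A nonsplit extension with $E$ and $F$ stable is simple. Thus Lemma \ref{l:general} applies to $v$, and there is a dense open substack $\cZ^\circ\subset\cZ$ on which $E$, $V$, $F$ are slope-stable and those of rank at least $2$ are locally free.

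\begin{prop}\label{p:finite}
For general $V$, the scheme $\Quot^\circ(V,f)$ consists of finitely many reduced points $(E_i,F_i)$, all in $\cZ^\circ$. Moreover, $\theta(E_i,F_j)\ne0$ if and only if $i=j$.
\end{prop}

\begin{proof}
Take $V$ geometric generic, and take any point of $\Quot^\circ(V,f)$. The map $\Ext^1(V,V)\to\Ext^1(E,F)$ is zero by Lemma \ref{l:ks}(a). Since $\Ext^2(E,E)=\Ext^2(F,F)=0$, its cokernel has dimension at most $\ext^2(F,E)$. Therefore
\[
\hom(E,F)=\ext^1(E,F)\le\hom(E,F(K)).
\]
The multiplication $H^0(-K)\times\Hom(E,F(K))\to\Hom(E,F)$ has no zero divisors, and $h^0(-K)\ge2$. By Hopf's lemma on such bilinear maps, $\hom(E,F)>\hom(E,F(K))$ unless the latter is zero. So $\RHom(E,F)=0$. The point is thus isolated, reduced, and generic in $\cZ$.

If $E_i\to V\to F_j$ vanishes, it induces a nonzero map $F_i\to F_j$. This map is an isomorphism by stability, so $i=j$.
\end{proof}

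\section{A category for limits}\label{s:heart}

In this section and the next we work over an algebraically closed field $k\supset\CC$. Put $\mu_0=\mu(v)$ and define linear forms
\[
\rho(x)=-\chi(v,x),\qquad\delta(x)=\langle v,x\rangle,\qquad\delta'(x)=\delta(x)+d\,r(v)r(x),\qquad m=\delta+\delta'.
\]
Then $\rho(f)=B$, $\rho(v)=\rho(v(K))=\kappa$, and $-\chi(v(-K),x)=\rho(x)+\delta(x)$.

The \emph{slopes} of a sheaf are those of its Harder--Narasimhan factors, with torsion having slope $\infty$. Let $\cB$ be the usual tilt of the category of coherent sheaves \cite{Bri}. Its objects are the complexes $X$ in degrees $-1,0$ for which $\mathcal H^{-1}(X)$ has slopes $\le\mu_0$ and $\mathcal H^0(X)$ has slopes $>\mu_0$. It is a noetherian abelian category \cite[Lemma 6.17]{MS}, and $\delta\ge0$ on it.

The letter $U$ will denote a slope-stable bundle of class $v$ that is general with respect to the objects under discussion.

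\begin{lem}\label{l:test}
Let $X\in\cB$, and let $E,F$ be the outer terms of a sequence in $\cZ^\circ$.
\begin{enumerate}[(a)]
\item If $\Hom(U,X)=0$, then $\rho\ge0$ on subobjects of $X$. If $\Ext^1(U,X)=0$, then $\rho\le0$ on quotients of $X$. If $\Ext^1(U(-K),X)=0$, then $\rho+\delta\le0$ on quotients of $X$.
\item A sheaf $L$ with slopes in $[\mu_0-d,\mu_0]$ has $\rho(L)\ge0$.
\item We have $\Hom(U,F)=0$ and $\Ext^1(U(-K),E[1])=0$.
\item If $\Hom(U,X)=0$ and $\mathcal H^{-1}(X)$ has slopes $<\mu_0$, then $\Hom(E[1],X)=0$.
\item A sheaf $Y$ with slopes $\ge\mu_0$ and $\RHom(U,Y)=0$ has $\chi(f,Y)\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
The bundle $U$ moves in a positive-dimensional family. So it has no maps to a given sheaf with slopes $\le\mu_0$, and none from a given sheaf with slopes $\ge\mu_0$. By Serre duality, $\RHom(U,\cdot)$ and $\RHom(U(-K),\cdot)$ are concentrated in degrees $0,1$ on any given object of $\cB$, and $\RHom(U,L)$ is concentrated in degree $1$. This proves (a) and (b).

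For (c), write $U$ as an extension of general $F_1$ by general $E_1$. There are no maps from $E_1$ or $F_1$ to $F$, and none from $E$ to $E_1$ or $F_1$. Finally, $\Ext^1(U(-K),E[1])=\Hom(E,U)^*$.

In (d), the image of a map $E[1]\to X$ has $\rho\ge0$ and $\rho+\delta\le0$, so $\rho=\delta=0$. By the slope assumption it is a zero-dimensional sheaf. It vanishes because $\rho(\OO_p)<0$.

In (e), the image of a map $Y(-K)\to F$ has $\delta=0$ for the same reason, so it vanishes. Hence $\Ext^2(F,Y)=0$. For general $F$ we also have $\Hom(F,Y)\subset\Hom(U,Y)=0$.
\end{proof}

Fix a rational number $0<\epsilon<1/(m(f)+r(v))$ and put $\rho_\epsilon=\rho+\epsilon r$. By (b), $\rho_\epsilon<0$ on nonzero objects of $\cB$ with $\delta=0$. So $\rho_\epsilon+i\delta$ is a stability function on $\cB$. It has Harder--Narasimhan filtrations because $\cB$ is noetherian and $\delta$ is discrete \cite[Proposition 4.10]{MS}. We obtain a torsion pair
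\begin{align*}
\cT&=\{X\in\cB:\rho_\epsilon<0\text{ on all nonzero quotients of }X\},\\
\cF&=\{X\in\cB:\rho_\epsilon\ge0\text{ on all subobjects of }X\},
\end{align*}
and a heart $\cA=\langle\cF,\cT[-1]\rangle$ on which $\rho_\epsilon\ge0$.

The category $\cA$ is the heart of a stability condition with rational central charge, so it is noetherian \cite[\S5]{AP}. We will use the following consequence of the theory of Abramovich and Polishchuk \cite[\S\S2--3]{AP}:
\begin{quote}
$(\dagger)$ Let $V$ be a family of objects of $\cA$ over a smooth curve $\Gamma$, and let $p\in\Gamma$. Every short exact sequence of families of objects of $\cA$ over $\Gamma\setminus p$ with middle term $V$ extends over $\Gamma$.
\end{quote}
Indeed, they construct a heart on $S\times\Gamma$ that contains all such families, and an object of this heart has its fiber at $p$ in $\cA$ exactly when it has no torsion at $p$. Extend the quotient to an object without torsion, extend the map from $V$ after multiplying by a power of a uniformizer, and take its image and kernel.

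Let $\phi_1<\phi_0$ be the phases of the slopes $\mu_0-d$ and $\mu_0$ on $C$.

\begin{lem}\label{l:heart}
\begin{enumerate}[(a)]
\item The heart $\cA$ contains all sheaves with slopes in $[\mu_0-d,\mu_0]$, the terms of every sequence in $\cZ^\circ$, and the pushforwards of semistable objects on $C$ with phase in $(\phi_0-1,\phi_0)$. It also contains $\OO_p[-1]$ for all $p\in S$.
\item If $X\in\cF$, then $\mathcal H^{-1}(X)$ has slopes $<\mu_0-d$.
\item If $X\in\cA$, then $X|_C$ has phases in $[\phi_0-1,\phi_1+1]$.
\item If $X,Y\in\cA$, then $\Ext^{<0}(X,Y(K))=0$ and $\Ext^{>2}(X,Y)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $L$ has slopes in $[\mu_0-d,\mu_0]$, then every quotient of $L[1]$ in $\cB$ has the same form. So $L[1]\in\cT$, which also gives (b). Lemma \ref{l:test} gives $F\in\cF$ and $E[1]\in\cT$, and clearly $\OO_p\in\cT$.

Let $P$ be a semistable sheaf on $C$, and recall that $U|_C$ is semistable. If $P$ has slope $<\mu_0$, then $\Hom(U,P)=0$. Its subobjects have $\rho\ge0$ and $r\ge0$, so $P\in\cF$. If $P$ has slope $>\mu_0$, then $\Ext^1(U,P)=0$. Its quotients have $\rho\le0$ and $r\le0$. A nonzero quotient of rank zero is a quotient sheaf, so it has $\rho<0$. Thus $P\in\cT$.

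For $P$ of phase in $(\phi_0-1,\phi_0)$ and $j<0$, adjunction gives
\[
\Hom_C(X|_C,P[j])=0,\qquad \Hom_C(P[1-j],X(-K)|_C)=\Hom(P,X[j])=0.
\]
This proves (c). Hence $\Ext^{\le-2}_C(X|_C,Y|_C)=0$, and (d) follows from the restriction sequence and Serre duality.
\end{proof}

By (d), the functor $\Hom(X,Y(K))$ is left exact on $\cA$ in each variable. We use this without further comment.

\section{Limits in codimension one}\label{s:limits}

Call a slope-semistable vector bundle $V$ of class $v$ over $k$ \emph{nearly general} if $c(V)\le1$ and $V|_C$ has slopes in $(\mu_0-d,\mu_0+d)$. Fix such a $V$. This section proves the following statement.

\begin{prop}\label{p:limit}
Suppose $(e,f)$ has no blocking bundle. Let $0\to E\to V\to F\to0$ be exact in $\cA$, with $F$ of class $f$. Then $\Hom(E,V(K))=0$, and $F$ is a slope-semistable torsion-free sheaf.
\end{prop}

We will break $F$ into pieces that satisfy a quadratic inequality, and then show that the classes of such pieces can hardly add up to $f$.

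\subsection{Set-up}
In this section a \emph{quotient} is a nonzero quotient of $V$ in $\cA$, and a \emph{sub} is a nonzero subobject of $V(K)$ in $\cA$.

\begin{lem}\label{l:pieces}
\begin{enumerate}[(a)]
\item A quotient $X$ lies in degrees $-1,0$. The sheaf $\mathcal H^{-1}(X)$ has slopes $<\mu_0-d$, and $\mathcal H^0(X)$ has slopes $\ge\mu_0$. We have $\delta(X)\ge0$, $\delta'(X)\ge0$, $m(X)>0$, and $X|_C$ has phases in $(\phi_1,\phi_1+1]$.
\item For a sub $X$, the object $X[1]$ lies in $\cB$ and $\mathcal H^0(X)$ has slopes $\le\mu_0-d$. We have $\delta(X)\le0$, $\delta'(X)\le0$, $m(X)<0$, and $X|_C$ has phases in $[\phi_0-1,\phi_0)$.
\item A simple quotient or sub has $\Ext^2(X,X)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take cohomology with respect to $\cB$. The kernel of $V\to X$ lies in $\cT[-1]$, so $\delta(X)\ge0$. The $\cT$-part of $X$ is a quotient of $V[1]$ in $\cB$, so it is the shift of a slope-semistable sheaf of slope $\mu_0$. With Lemma \ref{l:heart}(b), this gives the slope bounds in (a), hence $\delta'(X)\ge0$. Similarly, a sub lies in $\cT[-1]$, and the kernel of $X[1]\to V(K)[1]$ in $\cB$ lies in $\cF$. This gives the slope bound and the signs of $\delta,\delta'$ in (b).

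The phase bounds follow by applying Lemma \ref{l:heart}(c) to $X$ and to the kernel or cokernel, using the assumption on $V|_C$. If $m(X)=0$, then $X$ has rank and degree zero, so $X|_C=0$ by the phase bounds. Then $X[1]$ is a zero-dimensional sheaf. This is impossible because $V$ is locally free.

The phase bounds also give $\Ext^{-1}_C(X|_C,X|_C)=0$. So $\Hom(X,X(K))$ injects into the space of endomorphisms that vanish on $C$, which proves (c).
\end{proof}

\begin{lem}\label{l:restrict}
Let $X,Y$ be complexes with $\mathcal H^{>0}(X)=0$ and $\Ext^{\le0}(\OO_p,Y)=0$ for all $p$. If $\Hom_C(X|_C,Y(jK)|_C)=0$ for all $j\ge0$, then $\Hom(X,Y)=0$.
\end{lem}

\begin{proof}
Every map $X\to Y$ lifts to $Y(jK)$ for all $j$. The space of maps $X\to Y(jK)$ is dual to $H^2(Y^\vee\otimes X((1-j)K))$. This group vanishes for $j\gg0$, since $Y^\vee\otimes X$ lies in degrees $\le1$.
\end{proof}

Every $Y\in\cA$ satisfies the hypothesis on $Y$, because $\OO_p\in\cA[1]$.

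\begin{lem}\label{l:semistable}
Let $X$ be a quotient.
\begin{enumerate}[(a)]
\item If $X$ is simple and $c(X)=0$, then $X|_C$ has a single phase.
\item Suppose $r(X)>0$. If $X|_C$ has a single phase, or if $X$ is simple and $c(X)\le1$, then $X$ is a slope-semistable torsion-free sheaf.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{l:ks}(b) and the phase bounds.

Suppose the conclusion of (b) fails. Let $Q$ be the Harder--Narasimhan quotient of $\mathcal H^0(X)$ of smallest slope, and form the triangle $R\to X\to Q$. Then $R\neq0$ and $\Ext^{\le0}(\OO_p,R)=0$. The slope bounds in Lemma \ref{l:pieces}(a) give $\langle Q,R\rangle>0$. So $Q|_C$ is a quotient sheaf of $\mathcal H^0(X|_C)$ of slope $<\mu(X)$, and $X|_C$ has more than one phase.

Hence $X$ is simple, and Lemma \ref{l:ks}(b) gives $X|_C=X_1\oplus X_2$ with $X_1,X_2$ stable and $\chi(X_1,X_2)=1$. Here $X_1$ is a vector bundle, since $r(X)>0$. Any class with slope strictly between $\mu(X_1)$ and $\mu(X)$ has rank greater than $r(X_1)$. It follows that $X_1$ is the only quotient sheaf of $\mathcal H^0(X|_C)$ of slope $<\mu(X)$. Thus $Q|_C=X_1$ and $R|_C=X_2$.

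We claim $\Hom(R,R(K))=0$. If $X_2$ is not torsion, this follows from Lemma \ref{l:restrict}. Otherwise $X_2$ has length one, so $R$ is torsion-free of rank one on an integral curve, and the claim follows from $\chi(R(K))<\chi(R)$.

Also $\Hom(R,Q(K))=0$ by slopes. Thus $\Ext^2(X,R)=\Ext^2(Q,Q)=0$, and Lemma \ref{l:ks}(a) gives $\ext^1(R,Q)\le1$. The other odd groups $\Ext^i(R,Q)$ vanish by the slope bounds. Hence
\[
\chi(Q,R)=\chi(R,Q)+\langle Q,R\rangle\ge0.
\]
But $\Ext^2(Q,R)=0$, and simplicity of $X$ gives $\Hom(Q,R)=0$ and $\Ext^1(Q,R)\ne0$. This is a contradiction.
\end{proof}

Put $\gamma(x)=\rho(x)-q(x)$. A quotient $X=V/N$ is \emph{basic} if it is simple and $\Hom(N,V(K))=0$. A sub $X$ is \emph{basic} if it is simple and $\Hom(V,V(K)/X)=0$.

\begin{lem}\label{l:basic}
\begin{enumerate}[(a)]
\item Let $X=V/N$ be a quotient with $\Hom(N,V(K))=0$. Then $\Ext^1(V,V)\to\Ext^1(V,X)$ is surjective, and
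\[
c(X)\le1-\gamma(X)+\ext^2(X,X).
\]
\item Every basic $X$ has $\gamma(X)\le1$. A basic quotient with $\gamma(X)=1$ has $c(X)=0$ and $\Ext^1(N,X)=k$.
\item If $X$ is basic with $\rho(X)=0$ and $q(X)=-1$, then $X$ is exceptional and $\RHom(U,X)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Surjectivity follows from $\Ext^2(V,N)=0$. So the Kodaira--Spencer classes of $X$ have image of codimension at most $1$ in $\Ext^1(V,X)$. Since $\Hom(V,V(K))=0$, we have $\Ext^2(V,X)=\Ext^2(N,X)=0$, and thus $\gamma(X)=\ext^1(N,X)-\hom(N,X)$. The inequality now follows from the exact sequence
\[
\Hom(N,X)\to\Ext^1(X,X)\to\Ext^1(V,X)\to\Ext^1(N,X)\to\Ext^2(X,X).
\]

(b) For a quotient, Lemmas \ref{l:ks}(a) and \ref{l:pieces}(c) give $\ext^1(N,X)\le1$. If $\gamma(X)=1$, then $\Hom(N,X)=0$, and $c(X)=0$ by (a). For a sub with cokernel $P$, the same lemmas give $\gamma(X)=-\chi(X,P)\le\ext^1(X,P)\le1$, and equality forces $\Hom(X,P)=0$.

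(c) The object $X$ is simple with $\Ext^2(X,X)=0$ and $\chi(X,X)=1$, so it is exceptional. If $X$ is a quotient, then $\Hom(V,X)$ and $\Ext^1(V,X)$ are one-dimensional. By (a), some first-order deformation of $V$ does not preserve the map to $X$. Hence $\RHom(U,X)=0$. If $X$ is a sub, the same argument applies to $\RHom(X,V(K))$, and we conclude by Serre duality.
\end{proof}

\subsection{A numerical inequality}
Let $J=[0,B]+\kappa\mathbb Z\subset\mathbb R$ and $\psi(y)=\int_0^y\mathbf 1_J$. Among intervals of a given length, one starting at $0$ meets $J$ in the largest measure, and one ending at $0$ meets it in the smallest. So $\psi$ is subadditive, and the function
\[
\eta(x)=(f,x)-\psi(\rho(x))
\]
satisfies $\eta(x+y)\ge\eta(x)+\eta(y)$. Note that $\eta(f)=0$.

\begin{lem}\label{l:numerical}
Let $x$ be an integral class with $(r(x),\deg x)\ne(0,0)$, $0\le\rho(x)\le\kappa$, and $\gamma(x)\le1$. Exclude the case $\rho(x)=0$, $q(x)=-1$.
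\begin{enumerate}[(a)]
\item If $\delta(x)\ge0$, then $\eta(x)\ge0$.
\item If $\delta(x)\le0$ and $\delta'(x)\le0$, then $\eta(-x)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\rho=\rho(x)$, $b=(f,x)$, and $b'=\rho-b$. Then
\[
\eta(x)=\max\{-b',\,b-B\},\qquad\eta(-x)=\max\{-b,\,b'-\kappa+B\}.
\]

First suppose $\rho=1$ and $q(x)=0$. By parity, $b$ is an integer and $\langle x,f\rangle$ is even. Choose $(\lambda,u)\ne(0,0)$ such that $x-\lambda e-uf$ has rank and degree zero. Then $\lambda D=\langle x,f\rangle$ and $(u-\lambda)D=\delta(x)$. Expanding $q(x-\lambda e-uf)\le0$ gives
\[
2b(u-\lambda)\ge\lambda(\lambda D-2)+\lambda^2A+u^2B>0.
\]
So $b\ge1$ in (a) and $b\le-1$ in (b), as required.

For the other cases put $\tau=d\,r(v)^2/4\ge\frac94$. Write $\delta=(h,\cdot)$ and $\delta'=(h',\cdot)$. The classes $h,h'$ have rank zero and first Chern class $-r(v)K$, so $q(h)=q(h')=(h,h')=4\tau$. The class $w=v-h/2$ satisfies
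\[
(w,\cdot)=\rho,\qquad q(w)=\kappa+\tau,\qquad(w,h)=-2\tau,\qquad(w,h')=2\tau.
\]
Let $\pi$ be the orthogonal projection to the Lorentzian space $w^\perp$. The vectors $\pi h,\pi h',\pi f$ have positive squares and pair positively with $\pi h$. So they lie in the same half of the positive cone.

We have $q(\pi x)=q(x)-\rho^2/(\kappa+\tau)\ge0$. For $\rho\le1$ this holds because $q(x)\ge\rho$ in the cases that remain. For $\rho\ge2$ it holds because $q(x)\ge\rho-1$ and $\kappa+\tau-\rho\ge2$. Moreover $\pi x\ne0$, since $\delta(w)<0<\delta'(w)$. In (a) we have $(\pi h,\pi x)\ge0$, so $(\pi f,\pi x)>0$. In (b) we have $(\pi h',\pi x)\le0$, so $(\pi f,\pi x)<0$. With $B'=\kappa+\tau-B$, these inequalities say
\[
b/B>b'/B'\ \text{ in (a)},\qquad b/B<b'/B'\ \text{ in (b)}.
\]
The classes $f$ and $w-f$ are orthogonal with squares $B$ and $B'$, so their orthogonal complement is negative definite. Hence, for every class $x$,
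\begin{equation}\label{e:plane}
\gamma(x)\ge\frac{b(B-b)}B+\frac{b'(B'-b')}{B'},
\end{equation}
with equality only if $x$ lies in their span.

Suppose (a) fails. Then $0<b<B$ and $0<b'<B'$, and \eqref{e:plane} gives
\[
1\ge\gamma(x)\ge\min\{B-b,b'\}\Big(\frac bB+1-\frac{b'}{B'}\Big)>\min\{B-b,b'\}.
\]
So the minimum is $\frac12$ and $\gamma(x)=1$. Since $b\notin\mathbb Z$, both $B$ and $q(x)$ are odd. Thus $\rho$ is even and at least $2$. If $b'=\frac12$, then $b$ and $B-b$ are at least $\frac32$. If $B-b=\frac12$, then $b'\ge\frac32$ and $B'-b'\ge\tau-\frac12\ge\frac74$. In both cases the right side of \eqref{e:plane} exceeds $\frac34+\frac14$, a contradiction.

Suppose (b) fails. Then $b\ge0$ and $B'-b'\ge\tau$, so $b'>0$ and $b<B$. By \eqref{e:plane} we get $\gamma(x)=1$, hence $\rho\ge2$. The same estimate as before gives $\min\{b,B'-b'\}<1$, so $b\in\{0,\frac12\}$. The right side of \eqref{e:plane} is at least $\frac{18}{17}$ if $b=0$, and at least $\frac14+\frac9{10}$ if $b=\frac12$. This is again a contradiction.
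\end{proof}

\subsection{Decomposing the limit}
Assume now that $(e,f)$ has no blocking bundle. By specialization, it has none over $k$ either.

\begin{lem}\label{l:excess}
Let $X$ be a quotient or a sub with $|m(X)|\le m(f)$. If $X$ is a sub, then $\eta(-X)>0$. If $X=V/N$ is a quotient, then $\eta(X)\ge0$, and the inequality is strict when $\Hom(N,V(K))\ne0$.
\end{lem}

\begin{proof}
Since $\delta(X)$ and $\delta'(X)$ have the same sign, $|r(X)|\le|m(X)|$. We also have $0\le\rho_\epsilon(X)\le\rho_\epsilon(v)$. By the choice of $\epsilon$, it follows that $0\le\rho(X)\le\kappa$, and that $r(X)\ge0$ if $\rho(X)=0$.

Suppose first that $X$ is basic. Lemmas \ref{l:basic} and \ref{l:numerical} apply unless $\rho(X)=0$ and $q(X)=-1$. In that case $X$ is exceptional and $\RHom(U,X)=0$. There are three possibilities.

If $X$ is a quotient of positive rank, it is a slope-semistable sheaf by Lemma \ref{l:semistable}. It is locally free because it is rigid. It does not block $(e,f)$, so $\eta(X)=(f,X)\ge0$.

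If $X$ is a quotient of rank zero, then $X|_C$ is torsion by Lemma \ref{l:semistable}(a), so $X$ is a torsion sheaf. Lemma \ref{l:test}(e) gives $\chi(X,f)<\chi(f,X)\le0$.

If $X$ is a sub, write $U$ as an extension of $F_1$ by $E_1$. Lemma \ref{l:test}(d) gives $\Hom(E_1,X)=0$, so $\Ext^1(F_1,X)=0$ and $\chi(f,X)\ge0$. From $r(X)\ge0$ and $\delta'(X)\le0$ we get $\langle X,f\rangle>0$. Hence $\eta(-X)=-(f,X)>0$.

For objects that are not basic we use induction on $|m(X)|$. If $X$ is not simple, take a nonzero endomorphism that is not invertible. Its image and cokernel express the class of a quotient as a sum of two quotients. Its kernel and image express the class of a sub as a sum of two subs.

If $X=V/N$ and $N\to V(K)$ is nonzero with kernel $N'$ and image $I$, then $[X]=[V/N']-[I]$. If $X$ is a sub and $V\to V(K)/X$ is nonzero with image $Q=X'/X$, then $-[X]=[Q]-[X']$.

In each case the two new objects have smaller $|m|$ by Lemma \ref{l:pieces}, and superadditivity of $\eta$ finishes the proof.
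\end{proof}

\begin{proof}[Proof of Proposition \ref{p:limit}]
Since $\eta(f)=0$, Lemma \ref{l:excess} gives $\Hom(E,V(K))=0$. If $F$ is simple, then $c(F)\le1$ by Lemma \ref{l:basic}(a), and Lemma \ref{l:semistable} applies. Assume that $F$ is not simple.

Call a nonzero quotient object $X$ of $F$ \emph{tight} if $m(X)\le m(f)$ and $\eta(X)=0$. By the choice of $\epsilon$, a tight object has $0\le\rho(X)\le B$, so $(f,X)=\rho(X)$. Then \eqref{e:plane} gives $\gamma(X)\ge0$, with equality only if $X=F$.

Choose a tight $X$ that is not simple, with $m(X)$ minimal. It has an endomorphism other than $0$ and $1$ that is idempotent or has square zero. Let $Y\subset X$ be the image and let $Y'=X/Y$. Both are tight by superadditivity, hence simple by minimality, hence basic by Lemma \ref{l:excess}. Therefore
\[
\gamma(Y)=\gamma(Y')=1,\qquad\gamma(X)=2-2(Y,Y').
\]
By Lemmas \ref{l:basic}(b) and \ref{l:semistable}(a), each of $Y|_C$ and $Y'|_C$ has a single phase.

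In the idempotent case $X=Y\oplus Y'$. Let $N,N'$ be the kernels of the maps from $V$ to $Y,Y'$. Then $\Ext^1(V,V)$ surjects onto $\Ext^1(V,X)$, and from there onto $\Ext^1(N,Y)\oplus\Ext^1(N',Y')=k^2$. This map kills the Kodaira--Spencer classes, contradicting $c(V)\le1$.

So the endomorphism has square zero, and it induces a surjection $Y'\to Y$. By Lemma \ref{l:restrict}, the phase of $Y'|_C$ is at most that of $Y|_C$, so $\langle Y',Y\rangle\ge0$. Also $\Hom(Y,Y'(K))\subset\Hom(Y',Y'(K))=0$. Among the groups $\Ext^2$ between $Y$ and $Y'$, only $\Ext^2(Y,Y')$ can therefore be nonzero. Lemmas \ref{l:ks}(a) and \ref{l:basic}(a) give
\[
-\chi(Y,Y')\le\ext^1(Y,Y')-\ext^2(Y,Y')\le c(X)-\ext^2(X,X)\le1-\gamma(X).
\]
The left side equals $1-\frac12\gamma(X)+\frac12\langle Y',Y\rangle$. Thus $\gamma(X)+\langle Y',Y\rangle\le0$, and both terms vanish. So $X=F$, and $F|_C$ has a single phase. Lemma \ref{l:semistable}(b) completes the proof.
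\end{proof}

\section{Blocking bundles}\label{s:blocking}

We return to the complex numbers.

\begin{lem}\label{l:block}
Suppose $X$ blocks $(e,f)$, and let $F\in M(f)$ be general. Then $\mu(X)<\mu(f)$, and $X$ has a nonzero torsion-free quotient sheaf $Y$ such that
\[
\chi(e,Y)=\chi(f,Y)=0,\qquad\mu_0\le\mu(Y)<\mu(f).
\]
Moreover, there is a map $Y\to F$ whose kernel has slopes $\le\mu_0-d$.
\end{lem}

\begin{proof}
Lemma \ref{l:test}(e) gives $\chi(f,X)\le0$, so $\chi(X,f)>0$. Hence $\mu(X)<\mu(f)$, and there is a nonzero map $X\to F$. Let $I$ be its image. Let $N$ be the part of its kernel with slopes $>\mu_0-d$, and put $Y=X/N$. We get a sequence $0\to L\to Y\to I\to0$ in which $L$ has slopes $\le\mu_0-d$.

We have $\Hom(U,L)=\Hom(U,I)=\Ext^2(U,N)=0$. It follows that $\RHom(U,Y)=0$ and $\Ext^1(U,L)=0$. Lemma \ref{l:test}(d) gives $\Hom(E,L)=0$, so $\Hom(E,Y)=0$. Since $\Ext^2(E,Y)=0$ by slopes, $\chi(e,Y)\le0$. Lemma \ref{l:test}(e) gives $\chi(f,Y)\le0$, and these two numbers have sum zero.

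If $\mu(Y)\ge\mu(f)$, then $Y$ is a subsheaf of finite colength in $F$. This would give $\rho(Y)\ge B>0$.
\end{proof}

\begin{prop}\label{p:noblock}
In cases (a)--(d) of Theorem B, the pair $(e,f)$ or its dual pair has no blocking bundle.
\end{prop}

\begin{proof}
In cases (a), (c), (d) we may assume $\bar q(f)\ge1$, after passing to the dual pair if necessary. Suppose $X$ blocks $(e,f)$. Let $t=r(X)$, so that $\bar q(X)=-1/t^2$, and put
\[
a=\frac{c_1(f)}{r(f)}-\frac{c_1(X)}{t},\qquad\xi=\frac{c_1(X)}{t}-\frac{c_1(v)}{r(v)}.
\]
Then $-K.a>0$ and $-K.\xi\ge0$. Applying \eqref{e:rr} to $\chi(v,X)=0$ and $\chi(v,f)=-B$ gives $\xi.(\xi-K)=\bar q(v)-1/t^2$ and
\begin{equation}\label{e:block}
0>\frac{2(f,X)}{r(f)t}=\bar q(f)-\frac1{t^2}-a^2=a.(2\xi-K)+\frac{2r(f)}{r(v)}\bar q(f)-\frac2{t^2}.
\end{equation}

Suppose $t\ge2$. Then $a^2>\frac34$ and $(2\xi-K)^2\ge d-1+4\bar q(v)>0$, so $a.(2\xi-K)>0$ by the Hodge index theorem. In case (a), \eqref{e:block} gives $0>2(f,X)>-2/t\ge-1$, which is impossible for an integer. In case (d) we have $\bar q(v)\ge\frac12$. So in cases (c) and (d) we have $(2\xi-K)^2>1$, hence $a.(2\xi-K)>\frac12$, contradicting \eqref{e:block}.

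Suppose $t=1$. Then $Y=X$ in Lemma \ref{l:block}, so $\chi(f,X)=0$. This says $a^2=-K.a+\bar q(f)-1\ge-K.a$, and the Hodge index theorem gives $a^2\ge d$. Substituting in \eqref{e:block}, we find
\[
a.(\xi-K)=1-\frac{r(f)}{r(v)}\bar q(f)\le\frac{r(e)}{r(v)}.
\]
But $(\xi-K)^2\ge d-1+\bar q(v)$, and this exceeds $r(e)^2/r(v)^2$ in cases (c) and (d). This contradicts the Hodge index theorem.

It remains to treat $t=1$ in case (a). Twist so that $f=(1,0,-n)$. Then $\chi(X)=n$ and $\deg X<0$, so $h^0(X^*(K))\ge n$. The bundle $U^*\otimes X$ has no cohomology, so all sections of $G=U^*\otimes X(-K)$ over $C$ extend to $S$. The bundle $G|_C$ is semistable of slope at least $1$, so $H^1(G|_C(-p))=0$ for general $p\in C$. Thus $G$ is generically generated by its sections, and multiplication gives $h^0(U^*)\ge n\,r(v)$. On the other hand, for a general extension $U$ there is an exact sequence
\[
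0\to\OO\to U^*\to E^*\to\OO_Z\to0,
\]
and $H^0(E^*)\cong H^0(E^*|_Z)$. So $h^0(U^*)=1+n\,r(e)-n<n\,r(v)$, a contradiction.

Finally, let $S=\PP^2$ and $r(f)\ge2$. If both pairs were blocked, Lemma \ref{l:block} would give classes $y,y'$ of positive rank with $\mu(y')\le\mu_0\le\mu(y)$ and
\[
\chi(e,y)=\chi(f,y)=\chi(y',e)=\chi(y',f)=0.
\]
The lattice of Chern characters has rank $3$, so $y'(K)$ is proportional to $y$. This contradicts the slopes.
\end{proof}

A blocking bundle of the dual pair can always be removed by a perturbation. Let $P$ be a general stable bundle on $C$ of slope $\mu(e)$, so that $\RHom(E,P)=0$ for general $E$. Put $f_\ell=\ell f+\ch(P)$.

\begin{lem}\label{l:perturb}
For $\ell\gg0$, the pair $(e,f_\ell)$ is good and its dual pair has no blocking bundle. A general sheaf in $M(f_\ell)$ is a deformation of an extension of $P$ by a direct sum of general sheaves in $M(f)$.
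\end{lem}

\begin{proof}
Take general $F_1,\dots,F_\ell\in M(f)$. The bundles $P^*\otimes F_j(-K)|_C$ are semistable of slope $>1$, hence globally generated. So for large $\ell$ there is a subbundle $P\subset\bigoplus F_j(-K)|_C$ with all components nonzero. Its preimage in $\bigoplus F_j(-K)$ is a torsion-free extension
\[
0\to\textstyle\bigoplus F_j\to G\to P\to0.
\]
Since $\Hom(F_j,P)=0$, an endomorphism of $G$ acts diagonally on $\bigoplus F_j$. It preserves the simple subbundle $P$, so it is scalar. As $\RHom(E,G)=0$, Lemma \ref{l:general}(a) shows that $(e,f_\ell)$ is good for $\ell\gg0$.

Suppose $(f_\ell^\vee,e^\vee)$ is blocked, and take $Y\to E^*$ from Lemma \ref{l:block}. Then $\chi(G\otimes Y)=0$ and $\mu(Y)<-\mu(e)$, so $\chi(P\otimes Y)<0$. Hence $\chi(F\otimes Y)>0$ for $F\in M(f)$.

The slope of $f_\ell^\vee+e^\vee$ tends to $-\mu(f)$. For large $\ell$, the sheaf $Y$ therefore has slopes $>-\mu(f)-d$, and the kernel $L$ of $Y\to E^*$ has slopes $<-\mu(f)$. Take $F$ general, in particular locally free at the singular points of $L$ and $Y/L$. Then $H^2(F\otimes Y)=0$, $H^0(F\otimes L)=0$, and $H^0(F\otimes Y/L)\subset H^0(F\otimes E^*)=0$. So $\chi(F\otimes Y)\le0$, a contradiction.
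\end{proof}

\section{The interpolation formula}\label{s:interp}

We now prove Theorem B. When $r(f)\ge2$, dualizing identifies the general sequences for $(e,f)$ with those for the dual pair. By Propositions \ref{p:finite} and \ref{p:noblock}, it remains to show that the theta sections span $W_f$ and $W_{e^\vee}$ when $(e,f)$ has no blocking bundle.

\subsection{The trace}
Write $M(v)$ as the usual GIT quotient of a smooth irreducible variety $T$ carrying a versal family of semistable sheaves. The pullback $T^\circ$ of $\cZ^\circ$ to $T$ is irreducible and \'etale over $T$. For $s\in W_f$ and $t\in W_{e^\vee}$, the ratio $g=s(F)t(E)/\theta(E,F)$ is a function on $T^\circ$. Its trace is the invariant rational function
\[
\Phi_{s,t}(V)=\sum_i\frac{s(F_i)\,t(E_i)}{\theta(E_i,F_i)}
\]
on $T$. If it has no pole along any divisor, then it is constant, since $M(v)$ is projective.

Let $\widetilde T$ be the normalization of $T$ in $\CC(T^\circ)$. Let $H\subset\widetilde T$ be a prime divisor, with ramification index $\nu$ over $T$. The different has order $\nu-1$ along $H$, and the trace of the inverse different is regular. So $\Phi_{s,t}$ is constant provided that
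\begin{equation}\label{e:different}
\operatorname{ord}_Hg\ge1-\nu\quad\text{for all }H.
\end{equation}

Choose \'etale coordinates $z_1,\dots,z_N$ near a general point of $H$, with $H=\{z_1=0\}$. Let $k$ be the algebraic closure of $\CC(z_2,\dots,z_N)$. The geometric generic fiber of $(z_2,\dots,z_N)$ is a smooth curve $\Gamma$ over $k$. Choose $p\in\Gamma$ over the generic point of $H$, and let $R=\OO_{\Gamma,p}$.

\begin{lem}
The sheaf $V_p$ is nearly general.
\end{lem}

\begin{proof}
It is the geometric generic member of a divisor in $T$. So $c(V_p)\le1$, and $V_p$ is locally free by Lemma \ref{l:general}(c), as $r(v)\ge3$. If $V_p$ is stable, Lemma \ref{l:ks}(b) shows that the slopes of $V_p|_C$ are within $1/r(v)$ of $\mu_0$.

Otherwise the divisor is a component of the strictly semistable locus. The stack of filtered sheaves with stable factors of the same slope is smooth over the stack of its factors, since all groups $\Ext^2$ between them vanish. So the stable factors of $V_p$ are generic, and $V_p|_C$ is semistable by Lemma \ref{l:general}(a).
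\end{proof}

By Lemma \ref{l:heart}(a) and $(\dagger)$, the universal sequence on a punctured neighborhood of $p$ extends to a triangle $E_R\to V_R\to F_R$ whose special fiber is exact in $\cA$. By Proposition \ref{p:limit}, $F_R$ is a family of slope-semistable sheaves. Thus $\operatorname{ord}s(F_R)\ge0$.

\begin{lem}\label{l:jacobian}
We have $\operatorname{ord}\theta(E_R,F_R)\le\nu-1$.
\end{lem}

\begin{proof}
The complex $\RHom(E_p,F_p)$ is concentrated in degrees $0,1$, so this order is the length of $\Ext^1(E_R,F_R)$. Proposition \ref{p:limit} and Nakayama's lemma give $\Ext^2(V_R,E_R)=\Ext^2(F_R,F_R)=0$. Hence both maps in
\[
T_T\otimes R\to\Ext^1(V_R,V_R)\to\Ext^1(E_R,F_R)
\]
are surjective, where $T_T$ is the tangent sheaf of $T$. Each $\partial/\partial z_j$ is a derivation of $R$. By naturality of Kodaira--Spencer classes, its image in $T_T\otimes R$ is killed by the composition. These images span a submodule of colength $\nu-1$.
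\end{proof}

So \eqref{e:different} holds as soon as $\operatorname{ord}t(E_R)\ge0$ for all $H$. To verify this we use the following observation:
\begin{quote}
$(\ddagger)$ If $G\in\cA$ and $\Hom(G,V_p(K))=0$, then $\RHom(E_p,G)$ is concentrated in degrees $0,1$.
\end{quote}
Indeed, $\Ext^2(E_p,G)$ is dual to $\Hom(G,E_p(K))\subset\Hom(G,V_p(K))$.

\subsection{Sections on the side of the quotient}
Let $t=\theta(\cdot,F_0)$ for general $F_0\in M(f)$. Then $(\ddagger)$ applies to $F_0$, so $\operatorname{ord}t(E_R)\ge0$ and $\Phi_{s,t}$ is constant.

The variety $T^\circ$ dominates $M(f)$. So $F_0$ occurs as a quotient of some $V$ in the open set over which $T^\circ\to T$ is finite. Evaluating $\Phi_{s,t}$ there and using Proposition \ref{p:finite}, we find that the constant is $s(F_0)$. This proves \eqref{e:interp} at general $F_0$, hence everywhere. Thus the $\theta(E_i,\cdot)$ form a basis of $W_f$, for every good pair without a blocking bundle.

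\subsection{Sections on the side of the kernel}
Now let $t\in W_{e^\vee}$ be arbitrary, and take $P$ and $f_\ell$ as in Lemma \ref{l:perturb}. Apply the result just proved to the pair $(f_\ell^\vee,e^\vee)$. It shows that $t^\ell\,\theta(\cdot,P)$ is a linear combination of sections $\theta(\cdot,G)$. By continuity, the sheaves $G$ may be taken in any dense open subset of $M(f_\ell)$.

Observation $(\ddagger)$ applies to $P$ and to general sheaves in $M(f)$. By Lemma \ref{l:perturb} and semicontinuity, $\RHom(E_p,G)$ is concentrated in degrees $0,1$ for general $G$. Therefore
\[
\ell\operatorname{ord}t(E_R)+\operatorname{ord}\theta(E_R,P)\ge0\qquad\text{for all }\ell\gg0.
\]
The second term is finite and independent of $\ell$, so $\operatorname{ord}t(E_R)\ge0$.

Thus every $\Phi_{s,t}$ is constant. Taking $s=\theta(E_0,\cdot)$ and evaluating as before gives
\[
t=\sum_i\frac{t(E_i)}{\theta(E_i,F_i)}\,\theta(\cdot,F_i),
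\]
which completes the proof of Theorem B.

The matrix $\theta(E_i,F_j)$ is diagonal and invertible, so $\theta$ induces an isomorphism $W_f^*\to W_{e^\vee}$. Theorem A and Corollary \ref{c:sd} now follow from Lemma \ref{l:gieseker}. For Theorem A, that lemma applies to $W_f$ because $r(f)=1$, and to $W_{e^\vee}$ because $c_1(f)=0$.

\section{Concluding Remarks}\label{s:concluding}

The idea of producing theta sections from an enumerative problem comes from the proofs of strange duality on curves by Belkale \cite{Bel} and by Marian and Oprea \cite{MO}. For quivers without relations, the analog of Theorem B is a theorem of Derksen, Schofield, and Weyman \cite{DSW}. Other approaches to strange duality on $\PP^2$, for particular families of classes, appear in \cite{Dan}, \cite{Abe}, and \cite{Yuan}.

The best possible form of Theorem B would have no hypothesis on blocking bundles. We have neither proved nor disproved it. A good pair left open must lie on a surface other than $\PP^2$, have both ranks at least $2$, have both discriminants below $1$ (at least one of them if $d=1$), and be blocked together with its dual. The hypothesis enters only through one case of Lemma \ref{l:excess}.

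We have also not treated classes with $q\le0$ or without stable sheaves. The case of two classes of rank one, which our definition excludes, is the classical one described in \cite[\S1.2]{BGJ}. Finally, our results concern the open part $\Quot^\circ(V,f)$. We make no claim about the components of the full quot scheme on which the kernel or the quotient is always unstable.

\end{document}
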